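# A zero–one law for nonlinear filters and Blackwell's problem in general state spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(X_n,Y_n)$ be an arbitrary stationary ergodic Markov chain in a Polish space, of which only $(Y_n)$ is observed. We prove that the total variation distance between the filter that knows $X_0$ and the filter that does not converges almost surely to $2(1-1/r)$ for some $r\in\{1,2,\ldots,\infty\}$, and never falls below this value. Thus the filter forgets $X_0$ if and only if the distance is less than one, with positive probability, at a single time. No nondegeneracy, domination or mixing is assumed. When $r$ is finite, Kunita's $\sigma$-field is generated by the observations and one independent uniform label in $\{1,\ldots,r\}$, and the filter is uniquely ergodic exactly when $r=1$. For positive Harris chains whose observations have densities, which may vanish, we show that $r$ is finite and express it in terms of the model. This solves Blackwell's unique ergodicity problem for such chains. We also prove converses which show how far the known hypotheses on the observations and on the signal can be weakened.

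## 1. Introduction

Let $(X_n,Y_n)$ be a Markov chain in a product of Polish spaces, and suppose that we see its second coordinate only. What the data say about the current hidden state is summarized by the nonlinear filter $\Pi_n=\mathbf P(X_n\in\cdot\,|Y_0,\ldots,Y_n)$. Two questions about its long-time behavior go back to Blackwell [3] and Kunita [14].

1. Is the filter *stable*, that is, does it forget how it was initialized?
2. Is it *uniquely ergodic*, that is, does the Markov chain $(\Pi_n,Y_n)$ have only one invariant measure?

Blackwell conjectured that, for finite chains, irreducibility implies unique ergodicity. Kunita's general approach reduces the matter to the identity
$$
\bigcap_{n\ge0}\sigma\{Y_k:k\le0\}\vee\sigma\{X_k:k\le -n\}=\sigma\{Y_k:k\le 0\}\qquad\mathbf P\text{-a.s.}\tag{1.1}
$$
for the stationary chain. His proof of this identity has a gap [1], and Blackwell's conjecture is false [10]. The standard counterexample takes the following form.

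**Example 1.1.** Let the $X_n$ be independent and uniform in $\mathbb Z/r\mathbb Z$, and let $Y_n=X_n-X_{n-1}$. Then $\Pi_n$ is uniform, while an observer who also knows $X_0$ knows $X_n$. The two filters stay at total variation distance $2(1-1/r)$ forever, and each defines an invariant measure.

Two lines of work give conditions that exclude this behavior. The first assumes that the observations are noisy. Van Handel [22] proved (1.1) for hidden Markov models with an absolutely regular signal and a strictly positive observation density. Tong and van Handel extended this to bivariate chains whose kernel is equivalent to a product kernel [20], and then to locally ergodic signals in infinite dimension [21]. These hypotheses cannot simply be dropped [18, 24], but they are not necessary. Observability provides a different sufficient condition [23]; see also [16].

The second line allows degenerate observations but requires a discrete signal. Kaijser [10] and Kochman and Reeds [13] gave sufficient conditions in terms of matrix products. Chigansky and van Handel [5] proved that the condition of Kochman and Reeds is necessary, and obtained a characterization when both state spaces are countable. For uncountable state spaces there are sufficient coupling and reachability conditions [7, 11], but we know of no characterization. Quite ordinary models are neither nondegenerate nor discrete.

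**Example 1.2.** Let $X_n=AX_{n-1}+B\xi_n$ be a stable Gaussian autoregression in $\mathbb R^d$, read by a one-bit sensor $Y_n=\operatorname{sign}(c^TX_n)$. The observation density vanishes on a half-space, and the signal need not have a transition density.

Our aim is to show that a single law governs all of these cases. Let $\Delta_n\in[0,2]$ be the total variation distance between $\Pi_n$ and the filter that is also given $X_0$. For *every* stationary ergodic chain there is an $r\in\{1,2,\ldots,\infty\}$ such that, almost surely,
$$
\inf_{n\ge 0}\Delta_n=\lim_{n\to\infty}\Delta_n=2(1-1/r).
$$
In particular, either $\Delta_n\ge1$ for all $n$, or $\Delta_n\to0$. If $r<\infty$, the two sides of (1.1) differ by exactly one uniform $r$-valued variable that is independent of the observations. In this sense Example 1.1 exhibits the only possible obstruction.

For positive Harris chains that satisfy the density assumption of [20] *without its positivity requirement*, we prove that $r$ is finite. We then obtain the following answer to both questions above:

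> The filter is stable, and is uniquely ergodic, if and only if any two initial states can either be told apart with certainty from the observations, or be brought to the same state while producing the same observations.

The proofs do not use Markov chains in random environments, on which [20, 22] are based. We instead factor a conditional likelihood ratio between the past and the future. When there are no observations, the limit $2(1-1/r)$ is a theorem of Berbee [2], and $r$ is the period of the chain. We also use the chain rule for information densities [17], the merging argument of Blackwell and Dubins [4], and the fact, familiar from Rokhlin's work [19], that atomic fibers of an ergodic extension are finite and uniform. In finite dimension, integers that play a role similar to $r$ occur in Friedman's work on road colorings [8] and in the dark subspaces of Maassen and Kümmerer [15].

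Section 2 states the results and gives conditions that are easy to verify. Section 3 develops the main tool, and Sections 4–7 contain the proofs. Two appendices collect standard facts and notation.

## 2. Preliminaries and main results

### 2.1. The canonical setup

Let $E,F$ be Polish spaces, $P$ a transition kernel on $E\times F$, and $\pi$ a $P$-invariant probability measure. We write $Z_n=(X_n,Y_n)$ for the coordinate process on $(E\times F)^{\mathbb Z}$, $\mathcal F$ for the Borel $\sigma$-field, $\Theta$ for the shift, and $\mathbf P$ for the law of the stationary chain. The law of $(Z_n)_{n\ge0}$ started from a measure $\mu$ or a point $z$ is $\mathbf P^\mu$ or $\mathbf P^z$.

*Our only standing assumption is that $\mathbf P$ is ergodic under $\Theta$.* Define
$$
\mathcal A_m=\sigma\{Z_k:k\le m\},\qquad \mathcal B_n=\sigma\{Z_k:k\ge n\},\qquad \mathcal Y_{m,n}=\sigma\{Y_k:m\le k\le n\},
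$$
and abbreviate $\mathcal Y^-=\mathcal Y_{-\infty,0}$, $\mathcal Y^+=\mathcal Y_{0,\infty}$ and $\mathcal Y=\mathcal Y_{-\infty,\infty}$. Relations between $\sigma$-fields are understood modulo $\mathbf P$-null sets. The total variation norm $\|\cdot\|$ is normalized so that mutually singular probability measures are at distance $2$.

### 2.2. The nonlinear filter

Put $\Pi_n^\mu=\mathbf P^\mu(X_n\in\cdot\,|\mathcal Y_{0,n})$ and $\Pi_n=\Pi_n^\pi$. By Lemma A.1 we can choose $\Pi^{\delta_z}_n$ jointly measurable in $z$ and the observations. Then $\hat\Pi_n=\Pi_n^{\delta_{Z_0}}$ is the conditional law of $X_n$ given $X_0,Y_0,\ldots,Y_n$ under every $\mathbf P^\mu$.

Lemma A.1 also provides a measurable map $\Psi$ such that $\Psi(\nu,y,Y_1)$ is a version of $\mathbf P^{\nu\otimes\delta_y}(X_1\in\cdot\,|Y_1)$ for all $\nu$ and $y$. Conditioning in two stages gives $\Pi^\mu_{n+1}=\Psi(\Pi_n^\mu,Y_n,Y_{n+1})$. So $(\Pi_n^\mu,Y_n)$ is a Markov chain whose kernel $\Gamma((\nu,y),\cdot)$ is the law of $(\Psi(\nu,y,Y_1),Y_1)$ under $\mathbf P^{\nu\otimes\delta_y}$. The *barycenter* $\int\nu\otimes\delta_y\,\mathsf m(d\nu,dy)$ of a $\Gamma$-invariant measure $\mathsf m$ is $P$-invariant.

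Let $\varepsilon_k(\mu)$ be the mass of the part of $\mu P^k$ that is singular with respect to $\pi$. It is nonincreasing in $k$. We call $\mu$ *attracted* if $\varepsilon_k(\mu)\to0$. Every $\mu\ll\pi$ is attracted, and for a positive Harris chain every $\mu$ is.

**Definition 2.1.** The filter is *stable* if $\|\Pi_n^\mu-\Pi_n^\nu\|\to0$ $\mathbf P^\mu$-a.s. whenever $\mu,\nu$ are attracted and $\mathbf P^\mu|_{\mathcal Y^+}\ll\mathbf P^\nu|_{\mathcal Y^+}$. It is *uniquely ergodic* if $\Gamma$ has exactly one invariant probability measure with barycenter $\pi$.

The absolute continuity requirement holds if $\mu\ll\nu$. It ensures that $\Pi_n^\nu$ is well defined under $\mathbf P^\mu$.

### 2.3. Main results

Let $\Delta_n=\|\hat\Pi_n-\Pi_n\|$, and let $\kappa_n$ be the mass of the part of $\Pi_n$ that is absolutely continuous with respect to $\hat\Pi_n$. We use the convention $1/\infty=0$.

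**Theorem 2.2.** *There is a constant $r\in\{1,2,\ldots,\infty\}$ such that, $\mathbf P$-a.s.,*
$$
\inf_{n\ge0}\Delta_n=\lim_{n\to\infty}\Delta_n=2\Big(1-\frac1r\Big),\qquad \sup_{n\ge0}\kappa_n=\lim_{n\to\infty}\kappa_n=\frac1r .
$$
*The time-reversed chain has the same value of $r$.*

We call $r$ the *index* of the model. The following zero–one law is immediate.

**Corollary 2.3.** *The following are equivalent:*

1. *$r=1$, that is, $\Delta_n\to0$ a.s.;*
2. *$\mathbf P(\Delta_n<1)>0$ for some $n$;*
3. *$\mathbf P(\kappa_n>1/2)>0$ for some $n$.*

Example 1.1 shows that both thresholds are sharp. For discrete models, condition 3 asks for one initial state and one compatible observation word such that the states reachable along that word carry more than half of the mass of $\Pi_n$. Kaijser's condition [10] asks that they carry all of it, for every compatible initial state.

The second result computes the $\sigma$-fields in Kunita's identity and in its time reversal.

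**Theorem 2.4.** *Suppose that $r<\infty$. There are random variables $L$ and $J$, each uniform in $\{1,\ldots,r\}$ and each independent of $\mathcal Y$, such that*
$$
\bigcap_{n\ge0}\mathcal Y^+\vee\mathcal B_n=\mathcal Y^+\vee\sigma(L),\qquad \bigcap_{n\ge0}\mathcal Y^-\vee\mathcal A_{-n}=\mathcal Y^-\vee\sigma(J).
$$
*Moreover, $L$ is $\sigma(X_0)\vee\mathcal Y^+$-measurable and $J$ is $\sigma(X_0)\vee\mathcal Y^-$-measurable.*

The third result relates the index to the two questions of the Introduction.

**Theorem 2.5.** *If $r=1$, the filter is stable and uniquely ergodic. If $2\le r<\infty$, it is neither.*

**Remark 2.6.** If $r=\infty$, then $\hat\Pi_n\perp\Pi_n$ for all $n$, and this does not decide unique ergodicity. The filter for $X_n=X_{n-1}/2+Y_n$, with i.i.d. Gaussian $Y_n$, is uniquely ergodic. The filter for Example 1.1 with the circle in place of $\mathbb Z/r\mathbb Z$ is not. Both models have infinite index.

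The next two assumptions exclude infinite index. They are imposed only where stated.

**Assumption 2.7 (Recurrence).** The set $H=\{z:\delta_z\text{ is attracted}\}$ has $\pi(H)=1$.

**Assumption 2.8 (Densities).** There are transition kernels $P_0$ on $E$ and $Q$ on $F$, and a measurable function $g\ge0$, such that
$$
P((x,y),dx'\,dy')=g(x,y,x',y')\,P_0(x,dx')\,Q(y,dy').
$$

Assumption 2.7 holds if the chain is absolutely regular, that is, if $\int\|P^n(z,\cdot)-\pi\|\,\pi(dz)\to0$. For a positive Harris chain, $H=E\times F$. Assumption 2.8 holds whenever $E$ or $F$ is countable, and for every hidden Markov model with an observation density. The nondegeneracy assumption of [20] is the case $g>0$.

**Definition 2.9.** Two states $z,z'\in E\times F$ *can merge* if, for some $n\ge0$, the laws of $(Y_0,\ldots,Y_n,X_n)$ under $\mathbf P^z$ and $\mathbf P^{z'}$ are not mutually singular. A finite set of states is *ambiguous* if no two of its elements can merge, and there is a nonzero measure $\rho$ with $\rho\le\mathbf P^z|_{\mathcal Y^+}$ for all of its elements $z$.

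**Theorem 2.10.** *Under Assumptions 2.7 and 2.8, the index is finite and equals the largest cardinality of an ambiguous subset of $H$. Consequently, the following are equivalent:*

1. *the filter is uniquely ergodic;*
2. *the filter is stable;*
3. *the identity (1.1) holds;*
4. *for all $z,z'\in H$, either $z$ and $z'$ can merge or $\mathbf P^z|_{\mathcal Y^+}\perp\mathbf P^{z'}|_{\mathcal Y^+}$.*

The last main result concerns the ergodicity hypothesis of [20, 22]. Van Handel [24] constructed a signal with trivial tail for which (1.1) fails in Gaussian noise. We show that *every* chain that is not absolutely regular gives rise to such a failure. No ergodicity is assumed in this statement.

**Theorem 2.11.** *Let $(X_n)$ be a stationary Markov chain in $E$, let $(X_n')$ be an independent copy, and let $(\eta_n)$ be independent standard Gaussian noise. Then $(X_n)$ is absolutely regular if and only if, for every measurable $h:E^2\to\mathbb R$, the identity (1.1) holds for the signal $(X_n,X'_n)$ with observations $Y_n=h(X_n,X_n')+\eta_n$.*

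For these models, (1.1) is equivalent to unique ergodicity of the filter by [24, Theorem 1.1]. So the absolutely regular chains form the largest class of signals, closed under independent products, for which Kunita's conclusion holds with every observation function.

### 2.4. Sufficient conditions

The following criterion needs neither Assumption 2.7 nor Assumption 2.8. It is proved in Section 6.

**Proposition 2.12.** *Suppose that $\pi(G)=1$ and that any two states in $G$ with the same second coordinate can merge. Then $r=1$.*

**Corollary 2.13.** *Suppose that Assumption 2.8 holds with $g>0$, and that*
$$
\int\|\mathbf P^z(X_n\in\cdot)-\mathbf P(X_n\in\cdot)\|\,\pi(dz)\to0.
$$
*Then $r=1$.*

*Proof.* Along a subsequence, the integrand tends to zero on a set $G$ of full measure. Let $Q_n(y,\cdot)$ be the law of the first $n$ steps of the chain with kernel $Q$ started at $y$. As $g>0$, the law of $(Y_1,\ldots,Y_n,X_n)$ under $\mathbf P^{(x,y)}$ is equivalent to $Q_n(y,\cdot)\otimes\mathbf P^{(x,y)}(X_n\in\cdot)$. Hence Proposition 2.12 applies to $G$. ∎

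For ergodic $\pi$, this recovers Theorems 2.9 and 2.12 of [20] without the time-reversed ergodicity hypothesis imposed there. We can also say exactly how much noise is needed.

**Corollary 2.14.** *Let $\Phi$ be a probability kernel from a Polish space $I$ to $F$. Consider hidden Markov models in which the $Y_n$ are conditionally independent given the signal, with laws $\Phi(h(X_n),\cdot)$. The filter is uniquely ergodic for every absolutely regular signal and every measurable $h$ if and only if no two of the measures $\Phi(a,\cdot)$ are mutually singular. The same is true for stability.*

*Proof.* Suppose that $\Phi(a,\cdot)\perp\Phi(b,\cdot)$. Let $X_n=(\xi_{n-1},\xi_n)$ with independent fair bits $\xi_n$, and let $h$ be $a$ or $b$ according as the two bits agree or not. Then $r=2$, as in Example 1.1.

Conversely, suppose that no two of the measures are singular, and let the signal be absolutely regular with marginal $\lambda$. The pair chain is then absolutely regular, hence ergodic. For $\lambda$-a.e. starting point, the law of $X_n$ tends to $\lambda$ in total variation. Signals $X,X'$ started at two such points can be coupled so that $X_n=X_n'$ with positive probability for some $n\ge1$.

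If a set separated the two laws of $(Y_1,\ldots,Y_n,X_n)$, then a.s. on this event its section at $X_n$ would separate $\bigotimes_{k=1}^n\Phi(h(X_k),\cdot)$ from $\bigotimes_{k=1}^n\Phi(h(X'_k),\cdot)$. This is impossible, as both dominate the product of the minima of their factors. Now apply Proposition 2.12. ∎

**Example 2.15.** In Example 1.2, suppose that $(A,B)$ is controllable and $c\ne0$. The sign may be replaced by any countably valued measurable function that is constant on a half-line. Assumptions 2.7 and 2.8 hold, and we verify condition 4 of Theorem 2.10.

Let $k\ge1$ be minimal with $c^TA^{k-1}B\ne0$. Then $Y_0,\ldots,Y_{k-1}$ are determined by the initial state. If they differ for $z$ and $z'$, the observation laws are singular. Otherwise, fix $n\ge\max(d,k)$. By controllability there is a $v$ such that, for every $u$, the noise sequences $u$ from $z$ and $u+v$ from $z'$ lead to the same $X_n$. The input $u_j$ first affects the output at time $j+k-1$. We can therefore choose $u_1,u_2,\ldots$ in turn so that both outputs lie in the interior of the half-line at times $k,\ldots,n$. This holds for an open set of $u$, so $z$ and $z'$ can merge. The filter is thus stable and uniquely ergodic.

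## 3. Conditional dependence ratios

For finite measures $\alpha,\beta$, we write $d\beta/d\alpha$ for the density of the absolutely continuous part of $\beta$ with respect to $\alpha$. We do not assume that $\beta\ll\alpha$.

### 3.1. Definition and chain rule

Let $\mathcal A,\mathcal B,\mathcal C\subset\mathcal F$ be $\sigma$-fields. As $L^1(\mathbf P)$ is separable, they are generated modulo null sets by real random variables $A,B,C$. Let $\mathsf M$ be the law of $(A,B,C)$. Let $\mathsf N$ be the law with the same $(A,C)$- and $(B,C)$-marginals under which $A$ and $B$ are conditionally independent given $C$. The *dependence ratio* is the a.s. finite random variable
$$
D(\mathcal A;\mathcal B\,|\,\mathcal C)=\frac{d\mathsf N}{d\mathsf M}(A,B,C).
$$

It is symmetric in $\mathcal A$ and $\mathcal B$, and depends only on $\mathcal A\vee\mathcal C$, $\mathcal B\vee\mathcal C$ and $\mathcal C$. Indeed, a change of generators is described by almost sure identities that involve $(A,C)$ alone or $(B,C)$ alone, and these hold under both $\mathsf M$ and $\mathsf N$. Generators with values in any Polish space may be used, and we often write them in place of their $\sigma$-fields. Shifting all three $\sigma$-fields composes $D$ with $\Theta$.

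**Lemma 3.1.** *Let $D=D(\mathcal A;\mathcal B|\mathcal C)$, $\alpha=\mathbf P(B\in\cdot\,|\mathcal A\vee\mathcal C)$ and $\beta=\mathbf P(B\in\cdot\,|\mathcal C)$.*

1. *$D=1$ a.s. if and only if $\mathcal A$ and $\mathcal B$ are conditionally independent given $\mathcal C$. The part of $\mathsf M$ that is singular with respect to $\mathsf N$ has mass $\mathbf P(D=0)$.*
2. *$D=(d\beta/d\alpha)(B)$. Thus $\mathbf E(D|\mathcal A\vee\mathcal C)\le1$ is the mass of the part of $\beta$ that is absolutely continuous with respect to $\alpha$, and*
$$\|\alpha-\beta\|=2\,\mathbf E\big((1-D)^+\,|\,\mathcal A\vee\mathcal C\big).$$
3. *If $\mathcal B\subset\mathcal A\vee\mathcal C$, then $D=\beta(\{B\})$.*

*Proof.* Part 1 follows from the definition. For part 2, note that $\mathsf M$ and $\mathsf N$ have the same $(A,C)$-marginal and have conditional laws $\alpha$ and $\beta$, and apply Lemma A.2. Part 3 is the case $\alpha=\delta_B$. ∎

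**Lemma 3.2 (Chain rule).** *Almost surely,*
$$
D(\mathcal A;\mathcal B\vee\mathcal B'|\mathcal C)=D(\mathcal A;\mathcal B|\mathcal C)\,D(\mathcal A;\mathcal B'|\mathcal B\vee\mathcal C).
$$

*Proof.* Disintegrate with respect to $B$ the conditional laws of $(B,B')$ given $\mathcal C$ and given $\mathcal A\vee\mathcal C$. Then apply Lemmas A.2 and 3.1(2). ∎

All factors are finite, so we obtain the following *positivity principle*. Almost surely on the event $\{D(\mathcal A;\mathcal B|\mathcal C)>0\}$, the ratio remains positive if $\mathcal A$ or $\mathcal B$ is replaced by a sub-$\sigma$-field, or if a sub-$\sigma$-field of either is added to $\mathcal C$.

### 3.2. Monotone limits

**Lemma 3.3.** *If $\mathcal G_n\uparrow\mathcal G$, then $D(\mathcal A;\mathcal G_n|\mathcal C)\to D(\mathcal A;\mathcal G|\mathcal C)$ a.s.*

*Proof.* Let $G_n$ generate $\mathcal G_n$, and form $\mathsf M,\mathsf N$ with $B=(G_1,G_2,\ldots)$. Let $p_n,q_n$ be their densities with respect to $(\mathsf M+\mathsf N)/2$ on $\sigma(A,C,G_1,\ldots,G_n)$. These bounded martingales converge to the densities $p,q$ on the full $\sigma$-field. Since $p>0$ $\mathsf M$-a.s., we have $q_n/p_n\to q/p$ $\mathsf M$-a.s. ∎

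The analogue for decreasing limits involves an exchange of intersection and supremum, and is false in general. It does hold if the ratios are eventually positive, because the exchange is valid under conditional independence (compare [25]).

**Lemma 3.4.** *Suppose that $\mathcal G_n\downarrow\mathcal G\supset\mathcal C$ and that $\mathbf P(D(\mathcal A;\mathcal G_n|\mathcal C)=0)\to0$. Then, almost surely,*
$$
D(\mathcal A;\mathcal G_n|\mathcal G)\to1\qquad\text{and}\qquad D(\mathcal A;\mathcal G_n|\mathcal C)\to D(\mathcal A;\mathcal G|\mathcal C).
$$

*Proof.* Put $D_n=D(\mathcal A;\mathcal G_n|\mathcal G)$. By the chain rule, $D(\mathcal A;\mathcal G_n|\mathcal C)=D(\mathcal A;\mathcal G|\mathcal C)D_n$. Hence $e_n:=\mathbf P(D_n=0)\to0$, and it suffices to prove the first assertion.

Choose generators $A,G,G_1,G_2,\ldots$, and form $\mathsf M,\mathsf N$ with $B=(G_1,G_2,\ldots)$ and $C=G$. On the sequence space, put
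$$
\mathcal H=\sigma(A,G),\qquad\mathcal H_n=\sigma(A,G,G_n,G_{n+1},\ldots).
$$
Then $D_n$ is $d\mathsf N/d\mathsf M$ computed on $\mathcal H_n$. It converges a.s. by the argument of Lemma 3.3, now with reverse martingales. Since $\mathbf E|D_n-1|\le\|\mathsf M-\mathsf N\|_{\mathcal H_n}$, it remains to show that this norm tends to zero.

For every $f\in L^1(\mathsf N)$ we have
$$
\mathbf E_{\mathsf N}(f|\mathcal H_n)\to\mathbf E_{\mathsf N}(f|\mathcal H)\quad\text{in }L^1(\mathsf N).\tag{3.1}
$$
Indeed, let $f=a(A)\,b(G,G_1,G_2,\ldots)$ with $a,b$ bounded. By conditional independence the two sides are $a\,\mathbf E(b|\mathcal G_n)$ and $a\,\mathbf E(b|\mathcal G)$, so (3.1) is reverse martingale convergence. Such products span a dense subspace of $L^1(\mathsf N)$.

Fix $k$, and write $\mathsf M=f\mathsf N+\mathsf M'$ on $\mathcal H_k$, where the singular part $\mathsf M'$ has mass $e_k$. By (3.1), and as $\mathsf M=\mathsf N$ on $\mathcal H$,
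$$
\limsup_{n\to\infty}\|\mathsf M-\mathsf N\|_{\mathcal H_n}\le e_k+\|f\mathsf N-\mathsf N\|_{\mathcal H}=2e_k .
$$
Now let $k\to\infty$. ∎

## 4. Proof of Theorems 2.2 and 2.4

We first determine the limiting dependence between past and future, without using the Markov property. We then translate the result into statements about the filter.

### 4.1. Dependence between past and future

For $m\le n$, define
$$
D_{m,n}=D(\mathcal A_m;\mathcal B_n|\mathcal Y_{m,n}),\qquad \mathcal S=\bigcap_{n\ge0}\mathcal Y^+\vee\mathcal B_n .
$$

**Proposition 4.1.** *Either $D_{0,n}=0$ a.s. for all $n\ge 0$, in which case we put $r=\infty$, or there is an integer $r\ge1$ with the following properties.*

1. *$\mathcal S=\mathcal Y^+\vee\sigma(L)$, where $L$ is uniform in $\{1,\ldots,r\}$, independent of $\mathcal Y$, and $\mathcal A_0\vee\mathcal Y^+$-measurable.*
2. *$D_{0,n}=r^{-1}U_nR_n$, where $U_n=D(\mathcal A_0;\mathcal Y^+|\mathcal Y_{0,n})$ and $R_n=D(\mathcal A_0;\mathcal B_n|\mathcal S)$ both tend to one a.s.*

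*Proof.* *Step 1: positivity.* By the positivity principle, $D_{m,n}>0$ implies $D_{m,n+1}>0$ and $D_{m-1,n}>0$ a.s. The union of the events $\{D_{m,n}>0\}$ is shift invariant, so it has probability zero or one. Probability zero is the first alternative, so suppose that the probability is one. Then $\mathbf P(D_{-n,n}>0)\uparrow1$, and by stationarity and monotonicity
$$
\mathbf P(D_{0,n}>0)\uparrow1 .\tag{4.1}
$$
Define
$$
V_{m,n}=D(\mathcal Y;\mathcal B_n|\mathcal Y_{m,\infty}),\qquad W_n=D(\mathcal A_0;\mathcal B_n|\mathcal Y).
$$
As $\mathcal Y^+\subset\mathcal B_n\vee\mathcal Y_{0,n}$ and $\mathcal Y\subset\mathcal A_0\vee\mathcal Y^+$, the chain rule gives
$$
D_{0,n}=U_n\,D(\mathcal A_0;\mathcal B_n|\mathcal Y^+),\qquad D(\mathcal A_0;\mathcal B_n|\mathcal Y^+)=V_{0,n}W_n.\tag{4.2}
$$
By (4.1), each of these factors is positive with probability tending to one.

*Step 2: the observations outside the window.* For $0\le k\le n$,
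$$
U_k=D(\mathcal A_0;\mathcal Y_{0,n}|\mathcal Y_{0,k})\,U_n .
$$
By Lemma 3.3, the first factor on the right tends to $U_k$ as $n\to\infty$. Hence $U_n\to1$ on $\{U_k>0\}$. Since $k$ is arbitrary, $U_n\to1$ a.s.

In the same way, the identity
$$
V_{k,0}=D(\mathcal Y_{m,\infty};\mathcal B_0|\mathcal Y_{k,\infty})\,V_{m,0},\qquad m\le k\le0,
$$
shows that $V_{m,0}\to1$ a.s. as $m\to-\infty$. By stationarity, $V_{0,n}\to1$ in probability.

*Step 3: conditioning on all observations.* Let $\mathcal T=\bigcap_n\mathcal Y\vee\mathcal B_n$ and $w_m=D(\mathcal A_m;\mathcal T|\mathcal Y)$. Both $\mathcal T$ and $\mathcal Y$ are shift invariant, so $w_m=w_0\circ\Theta^m$. By Lemma 3.3, $w_m\to D(\mathcal F;\mathcal T|\mathcal Y)$ a.s. as $m\to\infty$. The differences $w_{m+1}-w_m$ are identically distributed and tend to zero, so they vanish. By ergodicity there is therefore a constant $w$ with
$$
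D(\mathcal A_0;\mathcal T|\mathcal Y)=D(\mathcal F;\mathcal T|\mathcal Y)=w.\tag{4.3}
$$
Since $W_n=w\,D(\mathcal A_0;\mathcal B_n|\mathcal T)$, we have $w>0$.

Let $T$ generate $\mathcal T$, and let $\beta$ be its conditional law given $\mathcal Y$. By Lemma 3.1(3), almost surely $\beta(\{t\})=w$ for $\beta$-a.e. $t$. Thus $\beta$ is uniform on a finite set, and $r:=1/w$ is an integer.

By (4.3) and the chain rule, $D(\mathcal F;\mathcal T|\mathcal A_0\vee\mathcal Y)=1$. Lemma 3.1(3) then shows that
$$
\mathcal T\subset\mathcal A_0\vee\mathcal Y=\mathcal A_0\vee\mathcal Y^+.\tag{4.4}
$$
Finally, Lemma 3.4 with $\mathcal G_n=\mathcal Y\vee\mathcal B_n$ gives $W_n\to1/r$ a.s.

*Step 4: the label.* We apply Lemma 3.4 with $\mathcal G_n=\mathcal Y^+\vee\mathcal B_n$ and $\mathcal C=\mathcal Y^+$, first to $V_{0,n}$ and then to $V_{0,n}W_n$. Steps 2 and 3 identify the limits:
$$
D(\mathcal Y;\mathcal S|\mathcal Y^+)=1,\qquad D(\mathcal A_0;\mathcal S|\mathcal Y^+)=1/r.\tag{4.5}
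$$
The second application also gives $R_n\to1$ a.s. Part 2 now follows from (4.2), (4.5) and the chain rule.

Let $S$ be a real generator of $\mathcal S$. By (4.4), $\mathcal S\subset\mathcal T\subset\mathcal A_0\vee\mathcal Y^+$. So Lemma 3.1(3) and (4.5) show that the conditional law of $S$ given $\mathcal Y^+$ is uniform on $r$ points. Let $L$ be the rank of $S$ among these points. Then $L$ is uniform, is independent of $\mathcal Y^+$, and satisfies $\mathcal S=\mathcal Y^+\vee\sigma(L)$. By the first identity in (4.5), $L$ is conditionally independent of $\mathcal Y$ given $\mathcal Y^+$. Hence it is independent of $\mathcal Y$. ∎

**Remark 4.2.** This proof applies to any stationary ergodic process. It also applies when $\mathcal B_n$ is replaced by $\sigma\{\phi(X_k),Y_k:k\ge n\}$ for a measurable map $\phi$, such as the finite-dimensional projections used in [21].

### 4.2. Application to the filter

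*Proof of Theorem 2.2.* The Markov property at times $0$ and $n$, the chain rule and Lemma 3.1(1) give
$$
D_{0,n}=D(X_0;X_n|\mathcal Y_{0,n}).\tag{4.6}
$$
Therefore, by Lemma 3.1(2),
$$
\Delta_n=2\,\mathbf E\big((1-D_{0,n})^+|\sigma(X_0)\vee\mathcal Y_{0,n}\big),\qquad \kappa_n=\mathbf E\big(D_{0,n}|\sigma(X_0)\vee\mathcal Y_{0,n}\big).
$$
If $r=\infty$, then $\Delta_n=2$ and $\kappa_n=0$ for all $n$.

Let $r<\infty$. We have $\mathbf E(R_n|\mathcal A_0\vee\mathcal S)\le1$ and $\mathbf E(U_n|\mathcal A_0\vee\mathcal Y_{0,n})\le1$, and $U_n$ is $\mathcal A_0\vee\mathcal S$-measurable. Successive conditioning in $D_{0,n}=r^{-1}U_nR_n$ yields $\kappa_n\le1/r$. Consequently
$$
1-\Delta_n/2\le\kappa_n\le 1/r\qquad\text{for every }n\ge0.
$$
As $D_{0,n}\to1/r$ a.s., Lemma A.3 shows that the left side tends to $1/r$ a.s. This proves all the stated identities. Time reversal does not change the law of $D_{0,n}$, so it does not change $r$. ∎

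*Proof of Theorem 2.4.* The first identity is Proposition 4.1(1). The label $L$ is measurable with respect to both $\mathcal B_0$ and $\mathcal A_0\vee\mathcal Y^+$. The Markov property therefore gives
$$
L=\mathbf E(L|\mathcal A_0\vee\mathcal Y^+)=\mathbf E(L|\sigma(X_0)\vee\mathcal Y^+).
$$
The assertions about $J$ follow by applying this to the reversed chain, which is stationary, ergodic and Markov, and has the same index. ∎

## 5. Proof of Theorem 2.5

### 5.1. Stability

Suppose that $r=1$, and let $\mu$ be attracted. For $k\le n$, the conditional law of $X_n$ under $\mathbf P^\mu$ given $Z_0,\ldots,Z_k$ and $\mathcal Y_{0,n}$ is $\hat\Pi_{n-k}\circ\Theta^k$. Fixing versions of $\Pi_n$, we obtain from Jensen's inequality
$$
\|\Pi_n^\mu-\Pi_{n-k}\circ\Theta^k\|\le\mathbf E^\mu(\Delta_{n-k}\circ\Theta^k|\mathcal Y_{0,n}).
$$
Let $e_k^\mu$ be the upper limit of the left side as $n\to\infty$. By Lemma A.3 and Theorem 2.2,
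$$
\mathbf E^\mu(e^\mu_k)\le2\,\mathbf P^{\mu P^k}(\Delta_n\not\to0)\le2\varepsilon_k(\mu)\xrightarrow{k\to\infty}0.
$$

Now let $\mu,\nu$ be as in Definition 2.1. As $e_k^\nu$ is $\mathcal Y^+$-measurable, it tends to zero in $\mathbf P^\mu$-probability as well. For every $k$,
$$
\limsup_{n\to\infty}\|\Pi_n^\mu-\Pi_n^\nu\|\le e_k^\mu+e_k^\nu .
$$
So the filter is stable.

Conversely, suppose that $r<\infty$ and that the filter is stable. Let $\mu=f\pi$ for a bounded probability density $f$, and write $\zeta=f(Z_0)$. The Bayes formula gives, as in [20, Proposition 5.3],
$$
\mathbf E^\mu\|\Pi_n^\mu-\Pi_n\|=\mathbf E\big|\mathbf E(\zeta|\sigma(X_n)\vee\mathcal Y_{0,n})-\mathbf E(\zeta|\mathcal Y_{0,n})\big| .
$$
By the Markov property, the first conditional expectation equals $\mathbf E(\zeta|\mathcal Y^+\vee\mathcal B_n)$. Letting $n\to\infty$, we find that $\mathbf E(\zeta|\mathcal S)=\mathbf E(\zeta|\mathcal Y^+)$ for every such $f$. Thus $Z_0$ and $L$ are conditionally independent given $\mathcal Y^+$. But $L$ is $\sigma(Z_0)\vee\mathcal Y^+$-measurable, so it must be $\mathcal Y^+$-measurable. This forces $r=1$.

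### 5.2. Unique ergodicity

We use Kunita's construction of invariant measures [14]. Let $\mathcal G_0$ be a $\sigma$-field with $\mathcal Y^-\subset\mathcal G_0\subset\mathcal A_0$, and let $\mathcal G_1$ be its shift. Suppose that
$$
\mathcal G_1=\mathcal G_0\vee\sigma(Y_1).\tag{5.1}
$$
Put $M=\mathbf P(X_0\in\cdot\,|\mathcal G_0)$. The conditional law of $Z_1$ given $\mathcal G_0$ is $(M\otimes\delta_{Y_0})P$, so (5.1) gives $M\circ\Theta=\Psi(M,Y_0,Y_1)$. Hence the law of $(M,Y_0)$ is $\Gamma$-invariant with barycenter $\pi$. The choice $\mathcal G_0=\mathcal Y^-$ shows that such a measure exists.

Suppose that $r=1$, and let $\mathsf m$ be any invariant measure with barycenter $\pi$. Draw $(M_0,Y_0)$ from $\mathsf m$, draw $X_0$ from $M_0$, and run the chain, which is then stationary. Let $M_n$ be the conditional law of $X_n$ given $M_0,Y_0,\ldots,Y_n$. Then $(M_n,Y_n)$ has law $\mathsf m$, and $M_n$ is the conditional mean of $\hat\Pi_n$ given the same variables. So
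$$
\mathbf E\|M_n-\Pi_n\|\le\mathbf E\Delta_n\to0.
$$
Thus $\mathsf m$ is the weak limit of the laws of $(\Pi_n,Y_n)$, and is unique.

Suppose that $2\le r<\infty$. By Theorem 2.4,
$$
\mathcal K_n:=\bigcap_{m}\mathcal Y_{-\infty,n}\vee\mathcal A_m=\mathcal Y_{-\infty,n}\vee\sigma(J\circ\Theta^n)\subset \mathcal Y_{-\infty,n}\vee\sigma(X_n).\tag{5.2}
$$
As $\mathcal K_0\subset\mathcal K_1$, the label $J$ is a function of $J\circ\Theta$ once $(Y_k)_{k\le1}$ is fixed. Both labels are conditionally uniform on $r$ points, so this function is a.s. a bijection. Therefore $\mathcal K_0$ satisfies (5.1).

Since $J$ is determined by $X_0$ and $\mathcal Y^-$, but not by $\mathcal Y^-$ alone, there is a set $C$ for which $\mathbf P(X_0\in C|\mathcal K_0)$ and $\mathbf P(X_0\in C|\mathcal Y^-)$ are not a.s. equal. The first then has a strictly larger second moment than the second. Hence the invariant measures defined by $\mathcal K_0$ and $\mathcal Y^-$ are distinct. ∎

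## 6. Proof of Theorem 2.10

We first use the label $J$ to produce states that cannot merge. This also proves Proposition 2.12. We then show that the index is finite, and compare it with the size of ambiguous sets.

### 6.1. States that cannot merge

Suppose that $r<\infty$. Let $\mu_i$ be the conditional law of $Z_0$ given $\mathcal Y^-$ and $J=i$, and let $\gamma$ be the conditional law of $(Y_n)_{n\ge0}$ given $\mathcal Y^-$.

**Lemma 6.1.** *Let $\pi(G)=1$. For almost every value of $(Y_k)_{k\le0}$:*

1. *each $\mu_i$ is carried by $G\cap(E\times\{Y_0\})$;*
2. *$\mathbf P^{\mu_i}|_{\mathcal Y^+}=\gamma$ for every $i$;*
3. *for $\mu_1\otimes\cdots\otimes\mu_r$-a.e. $(z_1,\ldots,z_r)$, no two of the $z_i$ can merge.*

*Proof.* We have $\mathbf P(J=i|\mathcal Y^-)=1/r>0$. So, for almost every past, an almost sure event remains almost sure under each of the $r$ conditionings. This gives part 1.

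Since $\mathcal K_0\subset\mathcal A_0$, the measure $\mathbf P^{\mu_i}$ is the conditional law of $(Z_n)_{n\ge0}$ given $\mathcal Y^-$ and $J=i$. Part 2 follows because $J$ is independent of $\mathcal Y$.

By (5.2) and $\mathcal K_0\subset\mathcal K_n$, we can write $J=j_n((Y_k)_{k\le n},X_n)$ a.s. for each $n\ge0$. With the past fixed, the events $\{j_n=i\}$ are disjoint events determined by $(Y_0,\ldots,Y_n,X_n)$. The $i$th has full $\mathbf P^z$-probability for $\mu_i$-a.e. $z$. This gives part 3. ∎

*Proof of Proposition 2.12.* Lemma 6.1 excludes $2\le r<\infty$. Suppose that $r=\infty$. By (4.6) and the chain rule, $D(X_0;(Y_0,\ldots,Y_n,X_n)|Y_0)=0$ a.s. for every $n$. The corresponding measures $\mathsf M$ and $\mathsf N$ are then mutually singular, so there is a set $C$ with $\mathsf M(C)=1$ and $\mathsf N(C)=0$.

Draw $y$ from the law of $Y_0$, and draw $x,x'$ independently from $\mathbf P(X_0\in\cdot\,|Y_0=y)$. Almost surely, the section of $C$ at $x$ has probability one under $\mathbf P^{(x,y)}$ and probability zero under $\mathbf P^{(x',y)}$. As this holds for all $n$, the states $(x,y)$ and $(x',y)$ a.s. cannot merge. But both lie in $G$ a.s., a contradiction. ∎

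### 6.2. The index is finite

For the rest of this section, Assumptions 2.7 and 2.8 hold. We will twice use the following elementary fact: a finite measure that is absolutely continuous with respect to some product measure is absolutely continuous with respect to the product of its own marginals. Indeed, both marginal densities are positive almost everywhere with respect to that measure.

Let $\lambda$ be the law of $X_0$. By Assumption 2.7, there is an $n\ge1$ such that the law of $(X_0,X_n)$ is not singular with respect to $\lambda\otimes\lambda$. By Lemma A.1, there is a measurable set $C\subset E^2$ whose sections $C_x$ have full $\lambda$-measure, and such that $P_0^n(x,\cdot\cap C_x)\ll\lambda$. Then $\mathbf P((X_0,X_n)\in C)>0$.

By Assumption 2.8, the restriction to this event of the law of $(X_0,X_n,Y_0,\ldots,Y_n)$ is absolutely continuous with respect to
$$
\pi(dx_0,dy_0)\,\lambda(dx_n)\,Q_n(y_0,dy_1\cdots dy_n),
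$$
where $Q_n$ is as in the proof of Corollary 2.13. Under this measure, $x_0$ and $x_n$ are conditionally independent given $y_0,\ldots,y_n$.

So, with positive probability, the conditional law of $(X_0,X_n)$ given $\mathcal Y_{0,n}$ has a nonzero part that is absolutely continuous with respect to a product measure. By the fact above, this conditional law is not singular with respect to the product of its marginals. In view of (4.6), $\mathbf P(D_{0,n}>0)>0$, that is, $r<\infty$.

### 6.3. An ambiguous set of size $r$

For every $n\ge1$,
$$
D(X_0;\mathcal Y|\mathcal Y^-)=D(X_0;\mathcal Y_{1,n}|\mathcal Y^-)\,D(X_0;\mathcal Y|\mathcal Y_{-\infty,n}).
$$
Given $\mathcal Y^-$, the joint law of $X_0$ and $(Y_1,\ldots,Y_n)$ is absolutely continuous with respect to the product $\mathbf P(X_0\in\cdot\,|\mathcal Y^-)\otimes Q_n(Y_0,\cdot)$. So the first factor is positive a.s. The second factor is positive on $\{D_{0,n}>0\}$, by the positivity principle. By (4.1), the left side is positive a.s.

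It follows from Lemma 3.1(1) that, for almost every past, $\mathbf P^z|_{\mathcal Y^+}\ll\gamma$ for $\mu_i$-a.e. $z$ and every $i$. Fix such a past for which the conclusions of Lemma 6.1 also hold with $G=H$. Let $p_z$ be jointly measurable densities with respect to $\gamma$. By Lemma 6.1(2), $\int p_z\,\mu_i(dz)=1$ $\gamma$-a.e. Hence
$$
\int\Big(\int p_{z_1}\cdots p_{z_r}\,d\gamma\Big)\,\mu_1(dz_1)\cdots\mu_r(dz_r)=1 .
$$
So the common minorant $(\min_ip_{z_i})\gamma$ is nonzero for a set of $(z_1,\ldots,z_r)$ of positive measure. By Lemma 6.1, almost every tuple in this set is an ambiguous subset of $H$ with $r$ elements.

### 6.4. There is no larger ambiguous set

Let $\Lambda_n^z=\mathbf P^z(X_n\in\cdot\,|\mathcal Y^+)$, chosen jointly measurable, and fix versions of $\Sigma_n^j=\mathbf P(X_n\in\cdot\,|\mathcal Y^+,L=j)$ for $j=1,\ldots,r$. We have $R_n\to1$ and $\mathcal A_0\vee\mathcal S=\mathcal A_0\vee\mathcal Y^+$. Lemma 3.1(2) and the Markov property therefore give $\mathbf E\|\Lambda_n^{Z_0}-\Sigma_n^L\|\to0$. In particular,
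$$
d_n:=\min_j\|\Lambda^{Z_0}_n-\Sigma^j_n\|\to0\quad\text{in }\mathbf P\text{-probability}.
$$

For $k\le n$ we have $\Lambda_n^z=\mathbf E^z(\Lambda_{n-k}^{Z_0}\circ\Theta^k|\mathcal Y^+)$. Thus, $\mathbf P^z$-a.s., the distance from $\Lambda_n^z$ to the convex hull of the $r$ measures $\Sigma^j_{n-k}\circ\Theta^k$ is at most $\mathbf E^z(d_{n-k}\circ\Theta^k|\mathcal Y^+)$. Moreover,
$$
\limsup_{n\to\infty}\mathbf E^z(d_{n-k}\circ\Theta^k)\le2\varepsilon_k(\delta_z).
$$

Now let $\{z_1,\ldots,z_s\}\subset H$ be ambiguous, with common minorant $\rho$. Choose $k$, and then $n$, so that $\mathbf E^{z_i}(d_{n-k}\circ\Theta^k)<\|\rho\|/s$ for all $i$. By Markov's inequality, there is a set of observation paths of positive $\rho$-measure on which every $\Lambda_n^{z_i}$ is at distance less than one from the convex hull.

No two of the $z_i$ can merge, so for $\rho$-a.e. path the measures $\Lambda_n^{z_i}$ are carried by disjoint sets $C_i$. Fix a path with both properties. For each $i$, some element of the convex hull gives $C_i$ mass greater than $1/2$, and hence so does one of the measures $\Sigma^j_{n-k}\circ\Theta^k$. Different $i$ require different $j$, so $s\le r$.

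This identifies the index. Subsets of ambiguous sets are ambiguous, so condition 4 of Theorem 2.10 says precisely that $r=1$. The remaining equivalences follow from Theorems 2.4 and 2.5. ∎

## 7. Proof of Theorem 2.11

If $(X_n)$ is absolutely regular, so is the pair $\bar X_n=(X_n,X_n')$. Then (1.1) holds for every $h$ by [22], or by Corollary 2.13 and Theorem 2.4.

Conversely, suppose that (1.1) holds for every $h$ but that $(X_n)$ is not absolutely regular. The choice $h=0$ shows that $\bar X$ has trivial past tail. In particular, $\bar X$ and $X$ are ergodic. Consider $X$ with constant observations. Its index is not $1$, as $X$ is not absolutely regular. By Theorem 2.4 and tail triviality, the index must be infinite. Thus, with $\lambda$ the law of $X_0$,
$$
\mathbf P((X_0,X_t)\in\cdot)\perp\lambda\otimes\lambda\qquad\text{for all }t\ge0.\tag{7.1}
$$
The case $t=0$ shows that $\lambda$ has no atoms. We will construct a symmetric $h$ that lets an observer of the remote past keep track of which copy is which.

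### 7.1. The observation function

Choose a symmetric measurable *level* function $\ell:E^2\to\{0,1,\ldots\}$ with $\mathbf P(\ell(\bar X_0)\ge k)>0$ for all $k$. Put
$$
\tau_0=0,\qquad\tau_k=\max\{t<\tau_{k-1}:\ell(\bar X_t)\ge k\}.
$$
These times are finite a.s. by ergodicity.

For $k\ge0$ we choose increasing integers $N_k$, increasing constants $c_k>0$, successively finer finite partitions $q_k$ of $E$, and unions $C_{k,t}$ of cells of $q_k\times q_k$. We require each of the following events to have probability at least $1-2^{-k}/100$:

1. $\tau_{k+1}\ge-N_k$;
2. $|\eta_t|<c_k$ for $-N_k\le t\le0$;
3. $(X_s,X_t)\in C_{k,t-s}$ and $(X_s,X_t')\notin C_{k,t-s}$ for $-N_k\le s<t\le0$.

The third requirement can be met because $(X_s,X_t')$ has law $\lambda\otimes\lambda$. A set that separates the two measures in (7.1) can be approximated by finite unions of rectangles under both measures at once. The event $\Omega_0$ that 1–3 hold for all $k$ has probability at least $0.94$.

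Write $q_k(x)$ for the cell containing $x$. The *message* of $(x,x')$ consists of its level $\ell=\ell(x,x')$ and the unordered pair $\{q_\ell(x),q_\ell(x')\}$. There are finitely many messages of each level. Place them along the real line, in order of level, so that a message of level $k$ is at distance at least $2c_k$ from every other message. Let $h(x,x')$ be the position of the message of $(x,x')$. Then $h$ is symmetric.

### 7.2. Failure of the identity

Decode each $Y_t$ as the nearest message. On $\Omega_0$, this detects exactly the times in $[-N_k,0]$ at which the level is at least $k$, and reads the messages at those times correctly. So, on $\Omega_0$, the past observations determine every $\tau_k$ and every unordered pair $\{q_k(X_{\tau_k}),q_k(X'_{\tau_k})\}$.

If $q_{k+1}(X_{\tau_{k+1}})$ is also known, property 3 tells us which element of this pair is $q_k(X_{\tau_k})$. Since $\tau_n\le-n$, an observer who knows $(X_t)_{t\le-n}$ can start this recursion at $k+1=n$ and continue down to $k=0$. Thus, for every $n$, there is a guess of $q_0(X_0)$ based on $(Y_t)_{t\le0}$ and $(\bar X_t)_{t\le-n}$ that is correct on $\Omega_0$. Reverse martingale convergence and (1.1) yield
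$$
\mathbf E\Big(\max_{C\in q_0}\mathbf P(X_0\in C|\mathcal Y^-)\Big)\ge0.94 .
$$

On the other hand, $h$ is symmetric, so any $\mathcal Y^-$-measurable guess is as likely to equal $q_0(X_0')$ as to equal $q_0(X_0)$. These two cells are distinct on $\Omega_0$ by property 3. Such a guess is therefore correct with probability at most $0.53$. This contradiction completes the proof. ∎

## Appendix A: Auxiliary results

The first lemma is standard; see [6, V.58] and [12, Chapter 1].

**Lemma A.1.** *Let $\alpha,\beta$ be probability kernels from a measurable space to a Polish space. There is a jointly measurable version of $d\beta(s,\cdot)/d\alpha(s,\cdot)$. There is also a measurable set whose section at $s$ is $\alpha(s,\cdot)$-null and carries the singular part of $\beta(s,\cdot)$. A probability kernel with values in a product of two Polish spaces can be disintegrated measurably in the parameter $s$.*

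**Lemma A.2.** *Let $\alpha_1,\beta_1$ be probability measures, and let $\alpha_2,\beta_2$ be probability kernels to a Polish space. Then, $\alpha_1\otimes\alpha_2$-a.e.,*
$$
\frac{d(\beta_1\otimes\beta_2)}{d(\alpha_1\otimes\alpha_2)}(s,t)=\frac{d\beta_1}{d\alpha_1}(s)\,\frac{d\beta_2(s,\cdot)}{d\alpha_2(s,\cdot)}(t).
$$

*Proof.* Insert the Lebesgue decompositions of $\beta_1$ and $\beta_2$. By Lemma A.1, every term that contains a singular part is carried by an $\alpha_1\otimes\alpha_2$-null set. ∎

The last lemma is the dominated convergence theorem of Hunt [9] and of Blackwell and Dubins [4].

**Lemma A.3.** *If the variables $\xi_n$ are uniformly bounded and $\mathcal G_n\uparrow\mathcal G$, then*
$$
\limsup_n\mathbf E(\xi_n|\mathcal G_n)\le\mathbf E(\limsup_n\xi_n|\mathcal G)\quad\text{a.s.}
$$
*In particular, $\xi_n\to\xi$ a.s. implies $\mathbf E(\xi_n|\mathcal G_n)\to\mathbf E(\xi|\mathcal G)$ a.s.*

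*Proof.* For $n\ge N$, bound $\xi_n$ by $\sup_{j\ge N}\xi_j$. Apply martingale convergence, and let $N\to\infty$. ∎

## Appendix B: Notation list

| Symbol | Meaning | Section |
|---|---|---|
| $\mathcal A_m$, $\mathcal B_n$ | past and future of the chain | 2.1 |
| $\mathcal Y_{m,n}$, $\mathcal Y^\pm$, $\mathcal Y$ | observation $\sigma$-fields | 2.1 |
| $\Pi_n^\mu$, $\Pi_n$, $\hat\Pi_n$ | filters started from $\mu$, $\pi$ and the true state | 2.2 |
| $\varepsilon_k(\mu)$ | mass of the singular part of $\mu P^k$ | 2.2 |
| $\Delta_n$, $\kappa_n$, $r$ | distance, overlap and index | 2.3 |
| $H$ | set of attracted states | 2.3 |
| $D(\mathcal A;\mathcal B\mid\mathcal C)$, $D_{m,n}$ | dependence ratios | 3.1, 4.1 |
| $\mathcal S$, $\mathcal K_n$ | observations together with the remote future or past | 4.1, 5.2 |
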